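\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}

\title{Saito theory for normal Lagrangian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Math. Subj. Class.} 53D45, 32S35, 34M40, 53C07}

\begin{document}

\begin{abstract}
By the work of K. Saito and M. Saito, an irreducible germ of an
F-manifold with smooth spectral cover carries a Frobenius structure. We
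prove that the same is true when the spectral cover is only normal,
under the obviously necessary condition that the tangent algebra is
Gorenstein. The Frobenius structure has integer Stokes matrices and a
polarized mixed Hodge structure, and it extends to a cohomological field
theory in all genera. In this way the theory of primitive forms applies
to every normal Gorenstein Lagrangian singularity.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Milanov \cite{M1} builds the spectral curve of a simple singularity out
of its vanishing cycles, and asks what survives for other semi-simple
cohomological field theories. His input consists of a Milnor lattice,
period integrals, a flat structure, and an ancestor potential that is
regular along the caustic. All of these are produced from a function
with an isolated critical point. Such a function exists exactly when the
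spectral cover of the multiplication is smooth.

The goal of this paper is to show that the function is not needed. We
start from a multiplication whose spectral cover is normal, and we
construct the lattice, the periods, the Hodge structure, the flat
structure and the higher genus theory. Since there is no Milnor fiber,
each of them has to be obtained in a different way.

\subsection{F-manifolds}
Our reference is \cite{He1}. Let $(M,0)$ be a germ of an $N$-dimensional
F-manifold, with multiplication $\bullet$ and unit $e$. We assume that
the germ is {\em irreducible}, i.e., that $T_0M$ is a local algebra. The
{\em spectral cover} $L\subset T^*M$ is the analytic spectrum of the
sheaf of algebras $T_M$. The projection $\rho:L\to M$ is finite and flat
of degree $N$, and $T_M=\rho_*\cO_L$. We write $L_t=\rho^{-1}(t)$, and
$X(p)$ for the value of a vector field $X$ at $p\in L$.

Suppose that $L$ is normal. Then the multiplication is generically
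semi-simple, $L$ is Lagrangian, and the Liouville form has a holomorphic
primitive $u\in\cO_L$ that vanishes over $0$. The corresponding vector
field $E$ is an Euler field (see \cite[Section 3.2]{He1}). We call
$u_p:=u(p)$, $p\in L_t$, the {\em critical values} at $t$.

By a {\em Frobenius structure} we mean a flat, multiplication invariant,
holomorphic metric $g$ for which $e$ is flat, the multiplication is
potential, and $\operatorname{Lie}_Eg=(2-D)g$ for a constant $D$. If it
exists, then $T_0M$ is a Gorenstein algebra. If $L$ is smooth, then $M$
is the base of a miniversal deformation of an isolated hypersurface
singularity \cite[Theorem 5.6]{He1}, and Frobenius structures exist by
\cite{S,MS}.

\subsection{The main results}

\begin{theorem}\label{t1}
An irreducible germ of an F-manifold with normal spectral cover admits a
Frobenius structure if and only if the algebra $T_0M$ is Gorenstein.
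\end{theorem}

\begin{theorem}\label{t2}
The Frobenius structure in Theorem \ref{t1} can be chosen to have the
following properties.
\begin{enumerate}
\item[(a)] Its Stokes matrices have integer entries.
\item[(b)] The Dubrovin connection at $0\in M$ is regular singular and
defines a polarized mixed Hodge structure. Its monodromy is
quasi-unipotent.
\item[(c)] The Givental--Teleman classes $\Omega_{g,n}$, which are defined
at the semi-simple points, extend holomorphically to $M$.
\end{enumerate}
\end{theorem}

Normality cannot be omitted. There are generically semi-simple germs
with $T_0M=\C[x]/(x^3)$ that do not even have an Euler field
\cite[Theorem 5.30]{He1}.

\subsection{Lagrangian singularities}
Let $(q,p)$ be the standard coordinates on $T^*\C^n$. Using Givental's
miniversal Lagrangian maps \cite{G1} we get the following.

\begin{corollary}\label{c1}
Let $\Lambda\subset(T^*\C^n,0)$ be a normal Gorenstein Lagrangian germ,
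such that the algebra $A=\cO_\Lambda/(q_1,\dots,q_n)$ has finite
dimension $N$. Then $A$ is the tangent algebra of a germ of a Frobenius
manifold with the properties in Theorem \ref{t2}, whose spectral cover
satisfies $L\times\C^n\cong\Lambda\times\C^N$.
\end{corollary}

For $\Lambda=\{q=df(p)\}$ the algebra $A$ is the Jacobi algebra of $f$.
Table \ref{table1} lists five examples in which $\Lambda$ is singular, so
that they come from no hypersurface singularity. They are explained in
Appendix \ref{App}, together with an infinite series.

\begin{table}[htb]
\caption{Cones over homogeneous Legendrian varieties}\label{table1}
\begin{tabular}{lccccc}
$\PP\Lambda$ & $(\PP^1)^3$ & $LG(3,6)$ & $Gr(3,6)$ & $OG^+(6,12)$ & $E_7/P_7$\\
$n$ & $4$ & $7$ & $10$ & $16$ & $28$\\
$N$ & $6$ & $16$ & $42$ & $286$ & $13110$\\
$D$ & $1$ & $3/2$ & $2$ & $3$ & $5$
\end{tabular}
\end{table}

\subsection{Earlier work and the idea of the proof}
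David and Hertling \cite{DH} divide the construction of a Frobenius
structure into steps, two of which are difficult. One has to find a bundle
with a meromorphic connection and a pairing, a $(TEP)$-structure, and
then solve a Birkhoff problem for it. Their Conjecture 7.2 predicts the
existence of such bundles. We prove the existence of a $(TEP)$-structure
for normal Gorenstein spectral covers, and we solve the Birkhoff problem
as well. We do not discuss uniqueness.

Over the smooth part of $L$ the bundle can be glued, as a formal series
in $z$, from oscillatory integrals. The difficulty is to extend it. The
theorem of Kashiwara and Vilonen \cite{KV} extends holonomic systems
across sets of codimension $3$. Normality gives only codimension $2$, and
then each power of $z$ has an obstruction in an infinite dimensional
space. Our main observation is that the F-manifold identity removes the
first obstruction, and that this removes all the others. Namely, it
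forces a Hermitian--Einstein metric on a 2-dimensional slice to have
exponentially small energy. (In the examples of the Appendix the singular
locus has codimension at least $4$. I have not worked out one in which
it has codimension $2$.)

The energy argument follows Donaldson \cite{Do} and Simpson \cite{Si},
and the boundary values are glued as in \cite{GMN}. The integrality of
Stokes matrices goes back to Cecotti and Vafa \cite{CV}. Our proof of it
was suggested by the attractor flow of \cite{KS}. The Hodge structure is
obtained from the work of Hertling and Sevenheck \cite{HS}. Part (c) of
Theorem \ref{t2} is reduced to the $A_2$-singularity as in \cite{M2,J}.

\section{The local models}

From now on $L$ is normal and $T_0M$ is Gorenstein. We assume that
$N\geq3$, since otherwise $M$ is of type $A_1$ or $A_2$. We represent the
germ by a small ball and shrink it when necessary.

\subsection{An auxiliary metric}
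Choose a closed 1-form $\epsilon$ on $M$ that does not vanish on the socle
of $T_0M$. The pairing $(X,Y):=\epsilon(X\bullet Y)$ is non-degenerate,
though in general not flat. Let $\nabla$ be its Levi--Civita connection,
and let $\theta$ be the $\operatorname{End}(T_M)$-valued 1-form
$\theta_X=X\bullet$. Since $M$ is an F-manifold and $\epsilon$ is closed,
\cite[Theorem 2.15]{He1} gives
\begin{equation}\label{potential}
d^\nabla\theta=0.
\end{equation}

For $p\in L_t$ define $v(p)\in T_tM$ by $(v(p),X)=X(p)$, and put
$J(p)=(v(p),v(p))$. The vector $v(p)$ is an eigenvector of $\theta$, and
$J\in\cO_L$. At a semi-simple point
\begin{equation}\label{eigen}
X=\sum_{p\in L_t}\frac{X(p)}{J(p)}\,v(p),\qquad
(X,Y)=\sum_{p\in L_t}\frac{X(p)Y(p)}{J(p)} .
\end{equation}

\subsection{The bifurcation set}
Let $\cB\subset M$ be the hypersurface over which there are fewer than $N$
distinct critical values. For $W\subset M$ put $W^\circ=W\setminus\cB$.
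Let $Z$ be the union of $\rho(\operatorname{Sing}L)$ and the set over which
there are at most $N-2$ distinct critical values. Away from
$\rho(\operatorname{Sing}L)$ the F-manifold is locally a product of bases
of miniversal deformations. Hence $\operatorname{codim}Z\geq2$. Moreover,
every $t_0\notin Z$ has a neighborhood $U$ over which each component of
$L$ is the critical locus of a function
\[
F=u_p+x^2/2\qquad\text{or}\qquad F=c+x^3/3-sx,\qquad c,s\in\cO(U).
\]
The cubic occurs at most once.

We fix a generic 2-plane $P\subset M$ through $0$. It meets $Z$ only at
$0$, and away from $0$ it meets every component of $\cB$ transversally.
By the local Zariski theorem \cite{HL}, the map
$\pi_1(P^\circ)\to\pi_1(M^\circ)$ is surjective.

The {\em model lattice} $H^U$ is the free $\cO_{U\times\C}$-module with one
generator $dx$ for each quadratic $F$, and two generators $dx,\,x\,dx$ for
the cubic. For $t\in U^\circ$, the Lefschetz thimble through $p$ defines a
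functional
\begin{equation}\label{phase}
\Gamma_p(a\,dx)=(2\pi z)^{-1/2}\int a\,e^{-F/z}dx\ \sim\
e^{-u_p/z}\big(a(p)F''(p)^{-1/2}+O(z)\big).
\end{equation}
We give $H^U$ the connection for which these functionals are flat. Both
the residue pairing and \eqref{eigen} are non-degenerate, so $F''/J=b^2$
for a unit $b\in\cO_L$. We identify $T_M$ with $H^U/zH^U$ by
$X\mapsto Xb\,dx$. A choice of $J(p)^{1/2}$ then orients the thimble, by
the rule that the leading coefficient in \eqref{phase} is
$X(p)J(p)^{-1/2}$. With these conventions the models are canonical.

Away from $s=0$ the expansion \eqref{phase} identifies the $z$-adic
completion of the cubic model with that of two quadratic ones. Therefore
the completions glue to a locally free $\cO[[z]]$-module $\widehat H$ on
$M\setminus Z$, with a connection, such that
$\widehat H/z\widehat H=T_M$.

\subsection{Systems of thimbles}
Let $W=M$ or $W=P$. The {\em walls} in $W^\circ\times\C^*$ are the sets
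where $(u_q-u_p)/z>0$ for some $p\neq q$. A {\em system of thimbles} on
$W$ is a complex local system $\cV$ on $W^\circ\times\C^*$, together with
bases $\{\Gamma_p\}_{p\in L_t}$ of its fibers off the walls, such that the
following holds.
\begin{enumerate}
\item[(T1)] $\Gamma_p$ is locally constant. It depends on a choice of
$J(p)^{1/2}$ and changes sign with it.
\item[(T2)] The bases in two chambers adjacent to
$(t,z)\in W^\circ\times\C^*$ differ by adding to each $\Gamma_p$ a
combination of the $\Gamma_q$ with $(u_q-u_p)/z>0$.
\item[(T3)] Near a point of $\cB\setminus Z$, the coefficients in (T2)
between the two colliding critical values are those of the model.
\end{enumerate}

Let $S_\varphi(t)$ be the matrix that expresses the basis at
$\arg z=\varphi+0$ through the basis at $\arg z=\varphi-0$. For $t$ close
to $t_0\in W^\circ$ we have
\begin{equation}\label{wall}
S_\varphi(t_0)=\prod_{\varphi'\text{ close to }\varphi}S_{\varphi'}(t),
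\end{equation}
where $\varphi'$ decreases from left to right. This is the usual
isomonodromy condition. It determines the factors on the right, so a
system of thimbles has a unique continuation along every path in
$M^\circ$.

Fix $t_0\notin Z$, and call a ray {\em singular} if it contains a non-zero
difference of critical values at $t_0$. Over a small neighborhood of
$t_0$, and between two consecutive singular rays, (T2) and (T3) identify
$\cV$ with the local system of the model. In particular, $\cV$ extends to
$W\times\C^*$. Let us continue these identifications flatly up to a
singular ray. There they differ by a flat automorphism
\begin{equation}\label{jump}
1+\sum_{(c'-c)/z>0}n_{cc'} .
\end{equation}
Here $c,c'$ are critical values at $t_0$, and $n_{cc'}$ maps the thimbles
that belong to $c$ to those that belong to $c'$.

We say that the system is {\em integral} if all $S_\varphi$ are integer
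matrices and $S_\varphi=(S_{\varphi+\pi}^T)^{-1}$. The models are integral
by Picard--Lefschetz theory. For an integral system, the flat bundle
$\operatorname{Hom}(\cV,\cO)$ has a real structure and a flat pairing
\[
K(f,f')(z)=\sum_{p}f(\Gamma_p)(z)\,f'(\Gamma_p)(-z).
\]
We extend it to a sheaf $H$ on $W\times\C$. By definition, a section $f$
belongs to $H$ if all $e^{u_p/z}f(\Gamma_p)$ are bounded as $z\to0$,
locally uniformly in $t\in W^\circ$. For the model this recovers $H^U$, by
\eqref{phase}.

\subsection{The $tt^*$ metrics}
Let $r>0$. An {\em $r$-frame} at $t$ is a frame of $H$ over
$\{t\}\times\{|z|\leq1/r\}$ that is $K$-orthonormal and real on the
boundary circle. Let us glue $H$ to its complex conjugate along this
circle. An $r$-frame exists if and only if the resulting bundle on $\PP^1$
is pure and polarized in the sense of \cite{He2,HS}. This is an open
condition. Declaring the $r$-frames to be unitary, we get a Hermitian
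metric $h$ on $T_M=H/zH$ and a smooth identification of $H$ with the
pull-back of $T_M$. By \cite[Theorem 2.19]{He2} the connection along $t$
becomes
\begin{equation}\label{tt}
D_h-z^{-1}\theta-r^2z\,\theta^\dagger_h ,
\end{equation}
where $D_h$ is the Chern connection and $\theta_h^\dagger$ is the adjoint
of $\theta$. For a quadratic $F$ the $r$-frame is given by
$f(\Gamma_p)=e^{-u_p/z-r^2\bar u_pz}$.

A smooth function depending on $r$ is {\em moderate} if each of its
derivatives is locally $O(r^m)$ for some $m$, as $r\to\infty$. It is
{\em negligible} if each derivative is locally $O(e^{-\eta r})$ for some
$\eta>0$. For power series in $z$ these words refer to each coefficient.
Put $\langle z\rangle=|z|^{-1}+r^2|z|$.

We need the following standard fact (see \cite[Proposition 2.2]{Du} and
\cite[Section 9]{HS}). Suppose that a bundle on $\PP^1$ has frames on
finitely many sectors, whose transition matrices on the common rays are
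$1+O(e^{-\eta\langle z\rangle})$. Then for large $r$ it has a global frame
that differs from the given ones by matrices $1+O(e^{-\eta'r})$. The
correction is a Cauchy integral whose density is given by a Neumann
series. Hence the estimate is uniform in parameters, and it passes to the
Taylor coefficients at $z=0$. It also passes to the derivatives in the
parameters, if the hypothesis holds for them.

\begin{lemma}\label{cubic}
The cubic model has $r$-frames for all $r$ and $s$. The metric, the
identification of its completion with $T_M[[z]]$, and their inverses are
moderate. For $s\neq0$ they differ from those of two quadratic models by
negligible terms. The values of an $r$-frame on a flat basis of thimbles
form a matrix $e^{-c/z-r^2\bar cz}\,\Phi$, where
\begin{equation}\label{growth}
\|\Phi^{\pm1}\|\leq\exp\big(C(r^{-1}+|s|^{3/2})\langle z\rangle\big).
\end{equation}
\end{lemma}
\proof
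Existence is a special case of Sabbah's theorem on tame functions
\cite{Sa2} (see \cite[Theorem 11.2]{HS}). We may assume that $c=0$. After
rescaling $x$, an $r$-frame at $(s,z)$ becomes a $1$-frame at
$(\sigma,\zeta)=(r^{2/3}s,rz)$.

For large $|\sigma|$ we apply the above fact to the frames of the two
quadratic models, whose transition matrices are
$1+O(\exp(-\eta|\sigma|^{3/2}(|\zeta|+|\zeta|^{-1})))$. This proves the
comparison, the estimate \eqref{growth}, and polynomial bounds in
$\sigma$. For bounded $\sigma$ everything is smooth in $\sigma$. In this
range $\Phi$ satisfies a linear equation for $\zeta\partial_\zeta\Phi$ with
coefficients $O(|\zeta|+|\zeta|^{-1})$, which gives \eqref{growth} again.
\qed

\begin{lemma}\label{glue}
Let an integral system of thimbles be given, and let $t_0\notin Z$. Over a
neighborhood of $t_0$ the sheaf $H$ is locally free, its completion is
$\widehat H$, and it has $r$-frames for all sufficiently large $r$.
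\end{lemma}
\proof
Let $c$ be a critical value at $t_0$. The corresponding block of the
matrix of integrals \eqref{phase}, and its inverse, are
$e^{\mp c/z}O(e^{\eta'/|z|})$. Here $\eta'$ is as small as we wish if $U$
is small. So in the frame of $H^U$ the automorphisms \eqref{jump} are
$1+O(e^{-\eta/|z|})$. By the Malgrange--Sibuya theorem with parameters
(see \cite[Section II.6]{Sa1}), $\operatorname{Hom}(\cV,\cO)$ has a
holomorphic frame for small $z\neq0$ that differs on each sector from the
model frame by a matrix with an invertible asymptotic expansion. The
expansion is the same for all sectors. A section belongs to $H$ if and
only if its coefficients in this frame are holomorphic at $z=0$ for
$t\in U^\circ$, and hence for $t\in U$. This proves the first two
statements.

By \eqref{growth}, in the $r$-frames of the model the automorphisms
\eqref{jump} are $1+O(e^{-\eta\langle z\rangle})$, provided $U$ is small
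and $r$ is large. The identifications on the sectors respect $K$ and the
real structure. Therefore the bundle on $\PP^1$ is trivial, and its
Hermitian form is close to the identity matrix.
\qed

\section{From first order to all orders}

The aim of this section is the following proposition, which is the key
step of the paper.

\begin{proposition}\label{formal}
The restriction of $\widehat H$ to $P\setminus\{0\}$ is a free
$\cO[[z]]$-module.
\end{proposition}

All bundles in this section are restricted to $P$. We scale the linear
coordinates $t=(t_1,t_2)$ so that $P$ contains the ball $|t|\leq3$. Let $B$
be the unit ball. Put $\Theta=r\theta$. For a Hermitian metric $h$ on $T_M$,
let $F_h$ be the curvature of $D_h+\Theta+\Theta_h^\dagger$.

\subsection{The approximate solution}
On the shell $1/2\leq|t|\leq3$ we patch the models with a cut-off function
that does not depend on $r$. We use the cubic model near the caustic and
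the quadratic ones elsewhere. This gives a metric $h_0$ on $T_M$ and a
smooth isomorphism $\Psi:\widehat H\to T_M[[z]]$ that is the identity
modulo $z$. By Lemma \ref{cubic} they are moderate, and so are their
inverses. Since \eqref{tt} is flat for each model,
\begin{equation}\label{approx}
F_{h_0}\quad\text{and}\quad
\Psi\,\db\,\Psi^{-1}-(\db-r^2z\,\theta_{h_0}^\dagger)
\quad\text{are negligible.}
\end{equation}

The Dirichlet problem for the Hermitian--Einstein equation is always
solvable (see \cite{Do}, and \cite{ZZZ} for Higgs bundles). Thus there is
a smooth metric $h$ on $\overline B$ such that $h=h_0$ on $\partial B$ and
the contraction of $F_h^{1,1}$ with the Euclidean K\"ahler form is zero.

\subsection{The energy}

\begin{lemma}\label{energy}
We have $\int_B|F_h|_h^2=O(e^{-\eta r})$ for some $\eta>0$.
\end{lemma}
\proof
For any metric, write the $(1,0)$-part of the Chern connection as
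$\nabla+A$. Since $\nabla$ is holomorphic and satisfies \eqref{potential},
\[
F^{2,0}=[A,\Theta],\qquad F^{1,1}=\db A+[\Theta,\Theta^\dagger],\qquad
F^{0,2}=\db\Theta^\dagger ,
\]
where the commutators are graded. Consider the $(2,1)$-form
\[
\chi=\tr(A\wedge\db A)+2\tr(A\wedge[\Theta,\Theta^\dagger])
=\tr(A\wedge F^{1,1})+\tr(F^{2,0}\wedge\Theta^\dagger).
\]
We have $\tr([\Theta,\Theta^\dagger]^2)=0$ because $\Theta\wedge\Theta=0$.
So the first expression gives $d\chi=\tr(F\wedge F)$. The second
expression and \eqref{approx} show that $\chi(h_0)$ is negligible.

Put $a=A(h)-A(h_0)$. The two adjoints of $\Theta$ agree on $\partial B$.
After one integration by parts on the sphere we get
\[
\int_B\tr(F_h\wedge F_h)=\int_{\partial B}
\Big(\chi(h_0)+2\tr(a\wedge F_{h_0}^{1,1})+\tr(a\wedge\db a)\Big).
\]
By the Hermitian--Einstein equation, the left side is a positive constant
times $\int_B|F_h|^2_h$ (see \cite[Proposition 3.4]{Si}).

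Put $\phi=|t|^2-1$ and write $h_0^{-1}h=1+\phi\,\nu$, where $\nu$ is
self-adjoint. Then $a=\nu\,\partial\phi+O(\phi)$. On the sphere
$\db\phi=-\partial\phi$, so
\[
\tr(a\wedge\db a)|_{\partial B}=|\nu|^2\,\partial\phi\wedge\db\partial\phi .
\]
The form $\partial\phi\wedge\db\partial\phi$ is $U(2)$-invariant, and its
integral is $\int_B(\db\partial\phi)^2<0$. So it is a negative multiple
of the volume form. Therefore
\[
\int_B|F_h|^2_h+\int_{\partial B}|\nu|^2\ \leq\
Ce^{-\eta r}\Big(1+\int_{\partial B}|\nu|\Big),
\]
and the lemma follows from the Cauchy--Schwarz inequality.
\qed

\subsection{The size of the metric}

\begin{lemma}\label{size}
In a fixed holomorphic frame of $T_M$, the matrices $h$ and $h^{-1}$ are
$O(r^m)$ uniformly on $B$, for some $m$.
\end{lemma}
\proof
The value of $m$ may increase from line to line. If a holomorphic section
of a Hermitian--Einstein Higgs bundle spans a line invariant under the
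Higgs field, then the logarithm of its norm is subharmonic (see
\cite[Lemma 3.2]{Si}). We use this twice.

First, it applies to the components of $\theta$, which are sections of
$\operatorname{End}(T_M)$ commuting with $\theta$. By the maximum principle
$|\theta|_h\leq r^m$. So the mean curvature of $D_h$ is $O(r^m)$, and
$\Delta\log|X|_h\geq-r^m$ for every vector $X$ of our frame.

Second, the function $\max_{p\in L_t}\log|v(p)|_h$ is continuous and
subharmonic off $\cB$. Hence it is subharmonic, and $|v(p)|_h\leq r^m$.
Formula \eqref{eigen} gives $|X|_h\leq r^m/|\delta(t)|$, where
$\delta=\prod_{p\in L_t}J(p)$ is a non-zero holomorphic function.

Let $w=\max(\log|X|_h,\,m\log r)$. It is constant near $\partial B$, and we
extend it by this constant outside $B$. Then $\Delta w\geq-r^m$. So the
value of $w$ at any point is at most $O(1)$ plus its average over the ball
of radius $r^{-m}$ around that point. The average of $\log^+(1/|\delta|)$
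over such a ball is $O(\log r)$, uniformly in the center. This bounds $h$.
Finally, $\log\det h$ is harmonic, so it is $O(\log r)$. This bounds
$h^{-1}$.
\qed

\subsection{Proof of Proposition \ref{formal}}
Put $\alpha=-r^2\theta_h^\dagger$ on $B$, and
$\alpha=-r^2\theta_{h_0}^\dagger$ for $1\leq|t|\leq3$. This matrix of
$(0,1)$-forms is continuous and piecewise smooth. By \eqref{approx} and the
two lemmas,
\[
\alpha\wedge\alpha=0,\qquad\|\alpha\|_{L^\infty}=O(r^m),\qquad
\|\db\alpha\|_{L^2}=O(e^{-\eta r}).
\]
On the ball $|t|<2$ there is a homotopy operator $T$, bounded on $L^2$ and
on $L^\infty$, such that $\db T+T\db=1$ on $(0,1)$-forms (see
\cite[Chapter V]{R}). Define matrices $G_0=1$ and $G_k=-T(\alpha G_{k-1})$.
Each $G_k$ is bounded by a power of $r$. The errors $e_0=0$ and
$e_k=\db G_k+\alpha G_{k-1}$ satisfy
\[
e_k=T\db(\alpha G_{k-1})=T(\db\alpha\;G_{k-1}-\alpha\wedge e_{k-1}).
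\]
By induction they are exponentially small in $L^2$. In other words, if
$G=\sum G_kz^k$, then every coefficient of $(\db+z\alpha)G$ is
exponentially small.

Suppose that our frame of $T_M$ has been lifted to a holomorphic frame of
$\widehat H/z^k$ on $P\setminus\{0\}$. Lift it further to a smooth frame of
$\widehat H/z^{k+1}$. In this frame the holomorphic structure is
$\db+z^k\beta$, where $\beta$ is a $\db$-closed matrix of $(0,1)$-forms that
does not depend on $r$. We have to prove that $\beta$ is exact.

On the shell $1<|t|<2$, let $Y=1+Y_1z+\dots+Y_kz^k$ be the matrix of
$\Psi^{-1}G$ in this frame. By \eqref{approx}, $(\db+z^k\beta)Y$ tends to $0$
in $L^2$ modulo $z^{k+1}$, as $r\to\infty$. Its coefficient in front of $z^k$
is $\db Y_k+\beta$. Let $\kappa$ be a smooth function that equals $1$ near
$\overline B$ and has compact support in $|t|<2$. Then for every
polynomial $f$
\[
\int\beta\wedge\db\kappa\wedge f\,dt_1\wedge dt_2
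=\int(\beta+\db Y_k)\wedge\db\kappa\wedge f\,dt_1\wedge dt_2\ \longrightarrow\ 0 .
\]
So the integrals on the left vanish. They are the Laurent coefficients of
the class of $\beta$ in $H^1(P\setminus\{0\},\cO)$, hence this class is
zero. The frame lifts to $\widehat H/z^{k+1}$, and we conclude by induction
on $k$.
\qed

\section{The vanishing cycles}

\subsection{The period vectors}

\begin{proposition}\label{exist}
There is a system of thimbles on $P$.
\end{proposition}
\proof
Let $\cA\subset\cO[[z]]$ be the sheaf of series $g=\sum g_kz^k$ such that
locally $|g_k|\leq C^{k+1}k!$. The expansions \eqref{phase} of the Airy
integrals belong to $\cA$. Therefore $\widehat H$ is the completion of a
locally free $\cA$-module $\cN$ on $P\setminus\{0\}$. According to
\cite[Theorem 1.9]{KV}, a locally free $\cA$-module has a locally free
extension across an analytic set of codimension at least $2$ whenever its
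completion has one. By Proposition \ref{formal}, after shrinking $P$ we may
choose a frame of $\cN$.

For $t\in P^\circ$ and $p\in L_t$, let $e^{-u_p/z}\sum_k\psi_{p,k}z^k$ be the
column of the expansions \eqref{phase} of this frame. After multiplication
by $z^{1/2}$ it solves a system
\[
z^2\partial_zy=Qy,\qquad z\partial_{t_j}y=C_jy .
\]
The matrices $Q$ and $C_j$ do not depend on $p$. By Hartogs' theorem and
the maximum principle their entries belong to $\cA(P)$. The eigenvalues of
$Q_0$ are the critical values. We define the {\em period vectors} by the
convergent series
\[
I_p(t,\lambda)=\sum_{k\geq0}\psi_{p,k}(t)\,
\frac{(\lambda-u_p)^{k-1/2}}{\Gamma(k+1/2)} .
\]
A series $g\in\cA$ acts on them through $z=\partial_\lambda^{-1}$:
\begin{equation}\label{conv}
g\cdot I=g_0I+\int_{u_p}^\lambda\widehat g(\lambda-\lambda')I(\lambda')\,d\lambda',
\qquad\widehat g(\lambda)=\sum_{k\geq0}g_{k+1}\frac{\lambda^k}{k!}.
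\end{equation}
The system becomes $\lambda I=Q\cdot I$ and
$\partial_{t_j}(z\cdot I)=C_j\cdot I$. Choose a closed disc $\mathbb D$ with
center $0$ such that $\widehat Q$ and $\widehat C_j$ converge on
$2\mathbb D$. Shrink $P$ so that all critical values lie in
$\frac12\mathbb D$. Away from the critical values, $\lambda I=Q\cdot I$ is a
Volterra equation of the second kind. So $I_p$ continues analytically
along every path in $\mathbb D$ that avoids them.

We claim that near $u_q$ every such continuation has the form
\begin{equation}\label{PL}
I_p=a\,I_q+\text{holomorphic},\qquad a\in\C .
\end{equation}
Indeed, formula \eqref{conv} with any base point close to $u_q$ defines an
action of $\cA_t$ on multivalued germs at $u_q$ modulo holomorphic ones. The
class of $I_p$ solves our system. The matrix with columns
$\sum_k\psi_{q',k}z^k$, $q'\in L_t$, is invertible over $\cA_t$. It transforms
the first equation into the scalar equations
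$(\lambda-u_{q'})Y=\frac12\partial_\lambda^{-1}Y$. Modulo holomorphic germs at
$u_q$, such an equation has only the zero solution if $q'\neq q$, and only
the multiples of $(\lambda-u_q)^{-1/2}$ if $q'=q$. This proves \eqref{PL}.
The second equation shows that $a$ is locally constant in $t$.

Thus the continuations of the period vectors span a local system $\cS$ of
finite rank. Its monodromy around $u_q$ is a reflection with
$(-1)$-eigenvector $I_q$. Let $\cV_{t,z}$ be the first homology group of
$\mathbb D$ relative to the boundary point in the direction of $z$, with
coefficients in $\cS$ and with $\cS/\C I_q$ as the coefficients at $u_q$. We
twist it by the local system spanned by $z^{-1/2}$. Off the walls, the rays
$u_p+z\mathbb R_{\geq0}$ with coefficients $I_p$ form a basis, after we slide
their ends to the boundary point. This basis satisfies (T1) and (T2). If the
segment $[u_p,u_q]$ contains no other critical value, then the coefficient
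in (T2) is determined by the number $a$ for that segment.

Near $t_0\in P\cap\cB$, $t_0\neq0$, our frame differs from the model frame
by an invertible matrix over $\cA$. Its action \eqref{conv} is defined on a
fixed small disc around the two colliding values, and it preserves the
relations \eqref{PL}. So the numbers $a$ between these values are those of
the model. This is (T3).
\qed

\subsection{Integrality}

\begin{proposition}\label{integral}
Every system of thimbles on $P$ is integral.
\end{proposition}
\proof
Put $S'_\varphi=(S_{\varphi+\pi}^T)^{-1}$. These matrices also satisfy
\eqref{wall}, and they have the same shape as $S_\varphi$. Call an ordered
pair $(p,q)$ {\em good} at $t\in P^\circ$ if, for $\varphi=\arg(u_q-u_p)$, the
$(p,q)$-entries of $S_\varphi(t)$ and $S'_\varphi(t)$ are equal to the same
integer. The {\em length} of the pair is $|u_q-u_p|$. Let $\mu(t)$ be the
smallest length of a bad pair, and $\mu(t)=\infty$ if there is none.

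Fix $t_0\in P^\circ$ and let $t$ be close to it. We claim that a pair whose
length at $t_0$ is at most $\mu(t_0)$ is good at $t$ if and only if it is
good at $t_0$. To see this, restrict the matrices in \eqref{wall} to those
critical values that lie on the segment $[u_p,u_q]$ at $t_0$. They become
unipotent triangular matrices with corner $(p,q)$, and \eqref{wall} still
holds. By induction on the length, all the other entries belong to good
pairs. The corner entry of a product is the sum of the corner entries plus
an integer polynomial in the other entries. Only one factor can have a
non-zero corner. The claim follows.

In particular, the set $\mu=\infty$ is open and closed in the connected
manifold $P^\circ$. Suppose that it is empty. By the claim, $-\log\mu$ is
locally the maximum of some of the pluriharmonic functions $-\log|u_q-u_p|$.
Hence it is plurisubharmonic on $P^\circ$. By (T3) it is bounded above near
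every point of $P\setminus\{0\}$, so it extends to a plurisubharmonic
function on $P\setminus\{0\}$. Since $\dim P=2$, the maximum principle on
discs shows that it is bounded above near $0$. But all critical values tend
to $0$ as $t\to0$, so $\mu(t)\to0$. This is a contradiction.
\qed

\begin{corollary}\label{onM}
There is an integral system of thimbles on $M$.
\end{corollary}
\proof
We continue the system from $P^\circ$ by means of \eqref{wall}. The result
is single valued, because $\pi_1(P^\circ)\to\pi_1(M^\circ)$ is surjective.
Integrality is preserved by \eqref{wall}. The coefficients in (T3) are
locally constant along $\cB\setminus Z$, and every connected component of
this set meets $P$.
\qed

\section{The Frobenius structure}

Let $H$ be the sheaf defined by the system in Corollary \ref{onM}.

\subsection{The Brieskorn lattice}

\begin{proposition}\label{free}
The sheaf $H$ is locally free on $M\times\C$, and $H/zH=T_M$.
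\end{proposition}
\proof
By Lemma \ref{glue}, $H$ is locally free outside the set $Z\times\{0\}$,
which has codimension at least $3$. We denote by $j$ the inclusion of the
complement of such a set. If $\mathcal F$ is locally free on the complement,
then $j_*\mathcal F$ is coherent and reflexive, and $R^1j_*\mathcal F$ is
coherent. Also $R^1j_*\cO=0$ (see \cite{ST} and \cite[Theorem 1.7]{KV}).

Choose linear subspaces $P=M_2\subset M_3\subset\dots\subset M_N=M$. Note
that $Z\cap M_k$ has codimension at least $2$ in $M_k$. Let $\mathcal F_k$ be
the restriction of $H$ to $(M_k\times\C)\setminus(Z\times\{0\})$.

The sheaf $j_*\mathcal F_2$ is locally the kernel of a map of free modules.
The same is then true for its $z$-adic completion, which therefore
coincides with the direct image of $\widehat H|_{P\setminus\{0\}}$. By
Proposition \ref{formal} the latter is free. So $j_*\mathcal F_2$ is locally
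free.

Suppose that $j_*\mathcal F_{k-1}$ is free near the origin, and let $w=0$ be
the equation of $M_{k-1}$ in $M_k$. In the exact sequence
\[
0\to j_*\mathcal F_k\xrightarrow{w}j_*\mathcal F_k\to j_*\mathcal F_{k-1}\to
R^1j_*\mathcal F_k\xrightarrow{w}R^1j_*\mathcal F_k\to0
\]
the sheaf $R^1j_*\mathcal F_k$ vanishes near the origin by Nakayama's lemma.
So $j_*\mathcal F_k$ is free modulo $w$, and hence free. Finally,
$H=j_*\mathcal F_N$ by the definition of $H$, and the isomorphism $H/zH=T_M$
extends across $Z$ by Hartogs' theorem.
\qed

\medskip
By Hartogs' theorem again, the connection of $H$ has Poincar\'e rank one
along $z=0$, with polar parts $-\theta/z$ and $(E\bullet)\,dz/z^2$. Likewise,
$K$ is holomorphic and non-degenerate. Thus $H$ is a variation of
TERP-structures of weight $0$ in the sense of \cite{He2}.

\subsection{The Hodge structure}

\begin{proposition}\label{pure}
For all sufficiently large $r$ there is an $r$-frame at $t=0$.
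\end{proposition}
\proof
Consider the discs $\Delta_w=\{|t_1|\leq\varepsilon,\ t_2=w\}\subset P$ for
$0\leq w\leq\varepsilon$, where $\varepsilon$ is small. The union of
$\Delta_\varepsilon$ and all the circles $\partial\Delta_w$ is a compact subset
of $P\setminus\{0\}$. By Lemma \ref{glue} there are $r$-frames over it for all
large $r$. Fix such an $r$. The set of $w$ for which $r$-frames exist over
the whole disc $\Delta_w$ is open and contains $\varepsilon$. It remains to
prove that it is closed.

For $|z|=1/r$, formula \eqref{tt} says that $h$ is a harmonic metric on the
flat bundle $H_z$. So $\log|\Gamma|_h$ is subharmonic on each of these discs,
for every flat section $\Gamma$ of the dual bundle. By the maximum
principle, the values of the $r$-frames on a flat basis of $\cV$ are bounded
uniformly in $w$, in $t\in\Delta_w$ and in $\arg z\in[0,2\pi]$.

Hence the matrices of the $r$-frames in a holomorphic frame of $H$ are
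uniformly bounded for $|z|\leq1/r$. By Schwarz reflection they are also
bounded on a slightly larger disc. If $t_n\to t$, then a subsequence of the
$r$-frames at $t_n$ converges. The limit is real on the circle and
$K$-orthonormal, so it is an $r$-frame at $t$.
\qed

\subsection{Proof of Theorem \ref{t1} and of Theorem \ref{t2} (a), (b)}
Let $H_0$ be the restriction of $H$ to $t=0$. Proposition \ref{pure} says
that $H_0$ induces a nilpotent orbit. Its polar part $E\bullet$ is
nilpotent. By \cite[Theorem 6.6]{HS}, a TERP-structure with these two
properties is regular singular, and it defines a polarized mixed Hodge
structure on the space of multivalued flat sections. (As usual, the weight
on the part where the monodromy has eigenvalue $1$ is shifted by one.) The
semi-simple part of the monodromy is an automorphism of this structure, so
its eigenvalues have absolute value $1$. The monodromy preserves the
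lattice spanned by the thimbles. By Kronecker's theorem it is
quasi-unipotent.

Now we can apply M. Saito's solution of the Birkhoff problem, which uses
only this Hodge structure (see \cite[Lemma 2.8 and Theorem 3.6]{MS},
\cite[Section 7.4]{He1} and \cite[Appendix B]{DS}). Deligne's splitting gives
a monodromy invariant filtration that is opposite to the Hodge filtration
and compatible with the polarization. It determines a frame of $H_0$ in which
$K$ is constant and the connection matrix is $(E\bullet+zV)\,dz/z^2$, with $V$
constant and semi-simple.

This frame defines an extension of $H_0$ to $z=\infty$ with a logarithmic
pole. The extension propagates flatly over $M$, and the resulting bundles on
$\PP^1$ stay trivial for $t$ close to $0$. Since $V$ is semi-simple, it has an
eigenvector $\omega$ outside the maximal ideal of $T_0M$. The corresponding
section of $H$ is a homogeneous primitive section. By
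\cite[Section VII.3]{Sa1} (see also \cite[Section 6]{DH}), the metric
\[
g(X,Y)=K(X\bullet\omega,Y\bullet\omega)|_{z=0}
\]
is a Frobenius structure for $(\bullet,e,E)$, and $H$ is its Dubrovin
connection. The Stokes matrices are products of the matrices $S_\varphi$, so
they are integral.
\qed

\subsection{Proof of Theorem \ref{t2} (c)}
Let us identify $\widehat H$ with $T_M[[z]]$ by means of the Frobenius
structure. At a semi-simple point, the expansions of the functionals
$e^{u_p/z}\Gamma_p$ form the inverse of Givental's $R$-matrix, up to the
convention for the sign of $z$. The Givental--Teleman classes \cite{G2,T} are,
in the notation of \cite{PPZ},
\[
\Omega=R.T.\Omega^{\rm triv},\qquad T=z(\mathbf 1-R^{-1}e).
\]
Here $\Omega^{\rm triv}$ is the sum of $N$ trivial theories, $\mathbf 1$ is its
unit, and the linear term of $T$ is summed with the dilaton equation. By
Hartogs' theorem it is enough to extend $\Omega$ across the points of
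$M\setminus Z$ at which the model contains a cubic.

Near such a point $\widehat H$ is the completion of $H^U$. So $R=GR^U$, where
$R^U$ is the $R$-matrix of $A_2\times A_1^{N-2}$, and $G$ is a symplectic
transformation whose coefficients are holomorphic on $U$. The coefficients
of $\xi=G^{-1}e$ are also holomorphic, and $\xi(0)$ is invertible in the
algebra. We have $\Omega=G.\Omega[\xi]$, where
\[
\Omega[\xi]=R^U.T_\xi.\Omega^{\rm triv},\qquad
T_\xi=z(\mathbf 1-(R^U)^{-1}\xi).
\]
The action of $G$ is a finite sum over stable graphs, so it is enough to prove
that $\Omega[\xi]$ is holomorphic. This theory is a direct sum, and only the
summand of type $A_2$ needs an argument.

Write $\xi(0)=b_0+b_1x$, where $x^2=s$, and treat the coefficients of $\xi$ as
independent variables. Fix $g$ and $n$. By the graph sum, for some $m$ the
class $(b_0^2-b_1^2s)^m\,\Omega_{g,n}[\xi]$ is a polynomial in $s^{\pm1/4}$ and
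in finitely many coefficients of $\xi$. On the other hand, $\Omega[1]$ is
Witten's shifted 3-spin class, which is polynomial in $s$ (see \cite{PPZ}). As a
power series in $1-\xi$, the theory $\Omega[\xi]$ is the translation of
$\Omega[1]$ by $z(1-\xi)$. So all its Taylor coefficients at $\xi=1$ are
polynomials in $s$. Therefore the above class is a polynomial in $s$ and $\xi$.
It remains to note that $b_0^2-b_1^2s$ is a unit.
\qed

\appendix

\section{Examples}\label{App}

\subsection{Proof of Corollary \ref{c1}}
Choose polynomials $f_1,\dots,f_N\in\C[p]$ that form a basis of $A$. Let
$(q,s;p,\sigma)$ be the coordinates on the cotangent bundle of
$M'=(\C^n\times\C^N,0)$. Define $L'\subset T^*M'$ by
\[
\sigma_j=f_j(p),\qquad(\widetilde q,p)\in\Lambda,\qquad\text{where}\quad
\widetilde q=q+\sum_js_j\,\partial_pf_j .
\]
On $L'$ we have
\[
p\,dq+\sigma\,ds=p\,d\widetilde q+d\sum_js_j\,(f_j-p\,\partial_pf_j),
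\]
so $L'$ is Lagrangian. It is isomorphic to $\Lambda\times\C^N$, hence
Cohen--Macaulay. Therefore it is finite and flat over $M'$, with fiber algebra
$A$.

The map $T_{M'}\to\cO_{L'}$ is surjective. Its kernel is a subbundle of rank
$n$, transversal to $M=\{q=0\}$. Since $L'$ is Lagrangian, the kernel is
involutive and its flows preserve $L'$. It follows that $L'$ is the product of
a Lagrangian $L\subset T^*M$ and the zero section of $T^*\C^n$. The germ $L$ is
normal and $T_M=\rho_*\cO_L$. By \cite[Theorem 3.2]{He1}, $M$ is an
F-manifold, so Theorems \ref{t1} and \ref{t2} apply.
\qed

\subsection{Legendrian varieties}
The varieties in Table \ref{table1} are Legendrian in $\PP^{2n-1}$ (see
\cite{LM}), so their cones are Lagrangian. They are homogeneous, and their
canonical bundles are $\cO(-k)$ with $k=2,4,6,10,18$. Hence the cones are
normal and Gorenstein. A generic Lagrangian subspace meets the cone only at the
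origin, and we take it as the subspace $q=0$. Then $N$ is the degree of the
variety, and $A$ is graded with socle in degree $n-k$.

Let us choose the $f_j$ homogeneous. The Euler field is
$\sum_j(1-\frac12\deg f_j)\,s_j\partial_{s_j}$. The metric pairs the unit with
the socle, so $D=(n-k)/2$.

\subsection{Determinantal varieties}
For $0<k<m$ let
\[
\Lambda=\{(X,Y)\in\operatorname{End}(\C^m)^2:\ XY=YX=0,\
\operatorname{rk}X\leq k,\ \operatorname{rk}Y\leq m-k\}.
\]
This is the conormal variety of the variety of matrices of rank at most $k$.
It is the birational image of the total space of the bundle
\[
\operatorname{Hom}(\C^m/V_1,V_2)\oplus\operatorname{Hom}(\C^m/V_2,V_1),\qquad
(V_1,V_2)\in Gr(m-k,m)\times Gr(k,m).
\]
The bundle is homogeneous and completely reducible. By Kempf's theorem \cite{K},
$\Lambda$ is normal and has rational singularities. The determinant of the
bundle is $\cO(-m,-m)$, which is the canonical bundle of the base. So the total
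space has trivial canonical bundle, and $\Lambda$ is Gorenstein. Corollary
\ref{c1} applies to every Lagrangian fibration, linear or not, whose fiber
through the origin has an isolated intersection with $\Lambda$.

\begin{thebibliography}{99}

\bibitem{CV} S. Cecotti and C. Vafa, \emph{On classification of $N=2$
supersymmetric theories}, Comm. Math. Phys. 158 (1993).

\bibitem{DH} L. David and C. Hertling, \emph{Meromorphic connections over
F-manifolds}, arXiv:1912.03331.

\bibitem{Do} S. Donaldson, \emph{Boundary value problems for Yang--Mills
fields}, J. Geom. Phys. 8 (1992).

\bibitem{DS} A. Douai and C. Sabbah, \emph{Gauss--Manin systems, Brieskorn
lattices and Frobenius structures I}, Ann. Inst. Fourier 53 (2003).

\bibitem{Du} B. Dubrovin, \emph{Geometry and integrability of
topological-antitopological fusion}, Comm. Math. Phys. 152 (1993).

\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin
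systems, and the WKB approximation}, Adv. Math. 234 (2013).

\bibitem{G1} A. Givental, \emph{Singular Lagrangian manifolds and their
Lagrangian maps}, J. Soviet Math. 52 (1990).

\bibitem{G2} A. Givental, \emph{Semisimple Frobenius structures at higher
genus}, Int. Math. Res. Not. (2001).

\bibitem{HL} H. Hamm and L\^e D. T., \emph{Un th\'eor\`eme de Zariski du type de
Lefschetz}, Ann. Sci. \'Ec. Norm. Sup. 6 (1973).

\bibitem{He1} C. Hertling, \emph{Frobenius manifolds and moduli spaces for
singularities}, Cambridge Univ. Press, 2002.

\bibitem{He2} C. Hertling, \emph{$tt^*$ geometry, Frobenius manifolds, their
connections, and the construction for singularities}, J. Reine Angew. Math. 555
(2003).

\bibitem{HS} C. Hertling and C. Sevenheck, \emph{Nilpotent orbits of a
generalization of Hodge structures}, J. Reine Angew. Math. 609 (2007).

\bibitem{J} F. Janda, \emph{Frobenius manifolds near the discriminant and
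relations in the tautological ring}, Lett. Math. Phys. 108 (2018).

\bibitem{KV} M. Kashiwara and K. Vilonen, \emph{Microdifferential systems and the
codimension-three conjecture}, Ann. of Math. 180 (2014), arXiv:1209.5124.

\bibitem{K} G. Kempf, \emph{On the collapsing of homogeneous bundles}, Invent.
Math. 37 (1976).

\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in
Donaldson--Thomas invariants, integrable systems and mirror symmetry},
arXiv:1303.3253.

\bibitem{LM} J. M. Landsberg and L. Manivel, \emph{Legendrian varieties}, Asian
J. Math. 11 (2007).

\bibitem{M1} T. Milanov, \emph{The Eynard--Orantin recursion for simple
singularities}, arXiv preprint, 2015.

\bibitem{M2} T. Milanov, \emph{Analyticity of the total ancestor potential in
singularity theory}, Adv. Math. 255 (2014).

\bibitem{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on
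$\overline{\mathcal M}_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28
(2015).

\bibitem{R} R. M. Range, \emph{Holomorphic functions and integral
representations in several complex variables}, Springer, 1986.

\bibitem{Sa1} C. Sabbah, \emph{Isomonodromic deformations and Frobenius
manifolds}, Springer, 2007.

\bibitem{Sa2} C. Sabbah, \emph{Fourier--Laplace transform of a variation of
polarized complex Hodge structure}, J. Reine Angew. Math. 621 (2008).

\bibitem{S} K. Saito, \emph{Period mapping associated to a primitive form}, Publ.
RIMS 19 (1983).

\bibitem{MS} M. Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst.
Fourier 39 (1989).

\bibitem{Si} C. Simpson, \emph{Constructing variations of Hodge structure using
Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1
(1988).

\bibitem{ST} Y.-T. Siu and G. Trautmann, \emph{Gap-sheaves and extension of
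coherent analytic subsheaves}, Lecture Notes in Math. 172, Springer, 1971.

\bibitem{T} C. Teleman, \emph{The structure of 2D semi-simple field theories},
Invent. Math. 188 (2012).

\bibitem{ZZZ} C. Zhang, P. Zhang and X. Zhang, \emph{Higgs bundles over
non-compact Gauduchon manifolds}, Trans. Amer. Math. Soc. 374 (2021).

\end{thebibliography}

\end{document}
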